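# Infinite loop spaces and the outer automorphism group of the hyperfinite II₁ factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the homology of the outer automorphism group of the hyperfinite II₁ factor $R$, regarded as an abstract group. The Connes–Jones obstruction defines a map $B\mathrm{Out}(R)\to K(\mathbb T,3)$, where $\mathbb T$ is the discrete circle, and we prove that this map is a homology isomorphism. Thus every characteristic class of $\Gamma$-kernels on $R$ is a function of the obstruction, with no amenability assumption on $\Gamma$. Following Pennig and Tridimas, we organise the tensor powers of $R$ into an $\mathbb I$-FCP, but we give all groups the discrete topology. We prove homological stability for its structure maps and identify the resulting infinite loop space by a swindle with random tensor powers. As a consequence, the trace-preserving automorphisms of the hyperfinite II$_\infty$ factor form an acyclic group.

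**Contents.** Introduction · 1. Preliminaries · 2. Split embeddings of the hyperfinite factor · 3. A proof of homological stability · 4. Random tensor powers · 5. The infinite loop space associated with $\mathrm{Out}(R)$ · 6. Appendix (Proofs of lemmas)

## Introduction

Symmetries of a factor $M$ that are specified only up to inner automorphisms are described by a $\Gamma$-kernel, that is, a homomorphism $\bar\alpha\colon\Gamma\to\mathrm{Out}(M)$ from a discrete group. We do not require it to be injective. After choosing representatives $\alpha_g$, one finds unitaries $u_{g,h}$ and scalars $\omega(g,h,k)$ with
$$
\alpha_g\circ\alpha_h=\mathrm{Ad}(u_{g,h})\circ\alpha_{gh},\qquad
\alpha_g(u_{h,k})\,u_{g,hk}=\omega(g,h,k)\,u_{g,h}\,u_{gh,k}.
$$
The class $\mathrm{ob}(\bar\alpha)=[\omega]\in H^3(\Gamma,\mathbb T)$ is the obstruction to lifting $\bar\alpha$ to a cocycle action.

For the hyperfinite II₁ factor $R$ and countable amenable $\Gamma$, this class determines an injective kernel up to conjugacy, by theorems of Connes, Jones and Ocneanu [Co77, Jo80, Oc85]. Amenability is essential here. Every countable non-amenable group has uncountably many outer actions on $R$ that are pairwise not outer conjugate [Jo83, BV15].

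It is therefore natural to ask whether kernels of general groups have further characteristic classes. Such a class is the same thing as a cohomology class of the abstract group $\mathrm{Out}(R)$. The identity kernel of this group gives a map
$$
\mathrm{ob}\colon B\mathrm{Out}(R)\longrightarrow K(\mathbb T,3),
$$
and the question is how much of the homology it detects. Connes proved that $\mathrm{Out}(R)$ is simple [Co75], so its first homology vanishes. The realisation of obstruction classes by Jones and Sutherland [Jo79, Su80] shows that its third homology is large. We know of no earlier computation in any degree greater than one.

The closest results on abstract groups are those of de la Harpe and McDuff [HM83]. They showed that the unitary group of a properly infinite von Neumann algebra is acyclic. Their argument uses infinite direct sums and does not apply to outer automorphism groups. On the topological side, Popa and Takesaki proved that $\mathrm{Aut}(R)$ is contractible [PT93], but this does not determine the homology of the underlying discrete group.

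Our starting point is a construction of Pennig and Tridimas [PT26]. For a strongly self-absorbing C\*-algebra $A$, they assemble the topological crossed modules $U(A^{\otimes n})\to\mathrm{Aut}(A^{\otimes n})$, studied in [GIP25], into an $\mathbb I$-FCP. Self-absorption makes the structure maps weak equivalences. Bökstedt's lemma then identifies the classifying space of the first crossed module with an infinite loop space. We carry out this plan for $R$, with discrete groups and with homology in place of homotopy. Our main result is Theorem 5.1.

**Theorem.** *The map $\mathrm{ob}\colon B\mathrm{Out}(R)\to K(\mathbb T,3)$ induces an isomorphism on integral homology. It identifies $K(\mathbb T,3)$ with the infinite loop space $\operatorname{hocolim}_{\mathbb I}B\mathrm{Out}(R^{\otimes n})$.*

In particular, every central extension of $\mathrm{Out}(R)$ splits, and $H_3(\mathrm{Out}(R))\cong\mathbb T$. We also obtain the homology of the automorphism group of the hyperfinite II$_\infty$ factor $R_{0,1}$. The table compares these results with what follows from [HM83].

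| Abstract group | Has the homology of | Reference |
|---|---|---|
| $U(M)$, $M$ properly infinite | a point | [HM83] |
| $\mathrm{Aut}(B(\ell^2))$ | $K(\mathbb T,2)$ | consequence of [HM83] |
| $\mathrm{Out}(R)$ | $K(\mathbb T,3)$ | Theorem 5.1 |
| trace-preserving automorphisms of $R_{0,1}$ | a point | Corollary 5.4 |
| $\mathrm{Aut}(R_{0,1})$ | $K(\mathbb R,1)$ | Corollary 5.4 |

Two difficulties arise in the discrete setting. First, the structure maps $\alpha\mapsto\alpha\otimes\mathrm{id}$ are no longer weak equivalences. They cannot be handled one subgroup at a time either, since Bernoulli shifts of non-amenable groups do not absorb the trivial action [Jo83]. We show instead that they are homology isomorphisms, and this holds for every McDuff factor (Theorem 3.1). The proof uses a poset of tensor factors up to unitary conjugacy. Its contractibility combines the general position argument of Segal and de la Harpe–McDuff [Se78, HM83] with the construction of tensor factors from central sequences [Mc70, Co75].

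Second, we have to identify the infinite loop space. A swindle in the manner of Mather [Ma71] would use infinite tensor powers. These exist for automorphisms, but not for unitaries, and hence not for elements of $\mathrm{Out}(R)$. We replace them by finite tensor powers with a random exponent, controlled by projections in an auxiliary copy of $R$. Such an operation converges even when the expected exponent is infinite, and this forces the stable homology of the crossed module to vanish. Sums over projections of geometrically decreasing trace were used in degree one by Fack and de la Harpe [FH80].

The paper is organised as follows. Section 1 contains background on factors, crossed modules and $\mathbb I$-FCPs. Section 2 introduces the poset of split embeddings, and Section 3 deduces homological stability. The swindle is carried out in Section 4. The main theorem and its consequences are proved in Section 5. Two technical lemmas from Section 2 are proved in the appendix.

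## 1. Preliminaries

**Conventions.** All groups are discrete, including $\mathbb T$ and $\mathbb R$. Homology has integer coefficients unless we say otherwise. Apart from ultrapowers, factors have separable predual. Embeddings are unital normal $*$-homomorphisms. We write $\otimes$ for the von Neumann tensor product, and infinite tensor products are taken with respect to the trace $\tau$. For $Q\subset M$ we put $Q^c=Q'\cap M$.

### 1.1. Tensor factors and central sequences

**Definition 1.1.1.** A subfactor $Q$ of a II₁ factor $M$ is a *tensor factor* if $Q$ and $Q^c$ generate $M$. In this case $Q^c$ is a factor and $M=Q\otimes Q^c$. The factor $M$ is *McDuff* if $M\cong M\otimes R$.

A countable tensor product of copies of $R$ is isomorphic to $R$, and so is every II₁ subfactor of $R$ [Co76]. We also use the splitting theorem of Ge and Kadison [GK96]: if $Q$ is a tensor factor of $M$ and $Q\subset P\subset M$ is an intermediate subfactor, then $Q$ is a tensor factor of $P$.

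Fix a free ultrafilter $\omega$ on $\mathbb N$. The following facts are standard; see [Co75, Section 1] and [Ta03, Chapter XIV].

**Lemma 1.1.2.** *Let $Q$ be a II₁ factor.*

1. *Every embedding $M_2\to Q^\omega$ is represented by a sequence of embeddings $M_2\to Q$.*
2. *If two such sequences $(\epsilon_n)$ and $(\epsilon_n')$ represent the same embedding, there are unitaries $y_n\in Q$ with $\mathrm{Ad}(y_n)\epsilon_n=\epsilon'_n$ and $\lim_\omega\|y_n-1\|_2=0$.*
3. *If $B\subset Q$ is a unital full matrix subalgebra, then $B'\cap Q$ is a II₁ factor and $B'\cap Q^\omega=(B'\cap Q)^\omega$.*

### 1.2. Crossed modules and their classifying spaces

A crossed module $\mathcal G=(\partial\colon H\to G)$ determines a group object in categories. Its group of objects is $G$ and its group of arrows is $H\rtimes G$, where $(h,g)$ goes from $g$ to $\partial(h)g$. The nerve $N_\bullet\mathcal G$ is therefore a simplicial group.

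A chain of $p$ composable arrows is determined by its first object and the $p$ composites that start there. These coordinates give a natural group isomorphism
$$
N_p\mathcal G\cong H^p\rtimes G, \tag{1.1}
$$
where $H^p$ is the direct product and $G$ acts diagonally. As in [PT26], we take the double nerve $\mathcal B^2\mathcal G=|[p]\mapsto BN_p\mathcal G|$ as the classifying space. It comes with a natural spectral sequence
$$
E^1_{p,q}=H_q(H^p\rtimes G)\ \Longrightarrow\ H_{p+q}(\mathcal B^2\mathcal G). \tag{1.2}
$$

**Proposition 1.2.1** ([MW50, Lo82]). *The space $\mathcal B^2\mathcal G$ is connected, with $\pi_1=\operatorname{coker}\partial$, $\pi_2=\ker\partial$ and no higher homotopy groups. Its $k$-invariant is the class of the crossed module in $H^3(\operatorname{coker}\partial,\ker\partial)$. If the action on $\ker\partial$ is trivial, this class gives a homotopy fibre sequence*
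$$
\mathcal B^2\mathcal G\to B(\operatorname{coker}\partial)\to K(\ker\partial,3).
$$

For a factor $M$ let $\mathcal G_M=(\mathrm{Ad}\colon U(M)\to\mathrm{Aut}(M))$. Its kernel is $\mathbb T$ and its cokernel is $\mathrm{Out}(M)$. With the appropriate sign convention, its class is the obstruction of the identity kernel. Thus $\mathcal B^2\mathcal G_M$ is the homotopy fibre of $\mathrm{ob}$.

A space or group is *acyclic* if it has the homology of a point. By the Serre spectral sequence, a map to a simply connected space is a homology isomorphism if and only if its homotopy fibre is acyclic.

### 1.3. $\mathbb I$-FCPs and Bökstedt's lemma in homology

Let $\mathbb I$ be the category of the sets $[n]=\{1,\dots,n\}$, $n\ge0$, and injections. An *$\mathbb I$-FCP* is a functor $X$ from $\mathbb I$ to spaces with a unit in $X([0])$ and natural products $X([m])\times X([n])\to X([m+n])$. The products are required to be associative, unital, and commutative up to the block permutation.

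**Proposition 1.3.1** ([Sc04, MT78]; see [PT26, Section 1]). *If $X$ is an $\mathbb I$-FCP and $\operatorname{hocolim}_{\mathbb I}X$ is connected, then the products make this space an infinite loop space.*

**Lemma 1.3.2.** *Suppose that $X$ sends every morphism between non-empty objects of $\mathbb I$ to a homology isomorphism. Then $X([1])\to\operatorname{hocolim}_{\mathbb I}X$ is a homology isomorphism.*

*Proof.* Restriction to the full subcategory $\mathbb I_{>0}$ of non-empty objects does not change homotopy colimits [PT26, Section 3]. In particular $B\mathbb I_{>0}\simeq B\mathbb I$, which is contractible because $[0]$ is initial. In the spectral sequence
$$
H_p(\mathbb I_{>0};H_qX)\Longrightarrow H_{p+q}(\operatorname{hocolim}_{\mathbb I}X)
$$
the coefficients form a local system on this contractible space. So only the column $p=0$ survives, and it equals $H_*(X([1]))$. ∎

## 2. Split embeddings of the hyperfinite factor

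Throughout this section $M$ is a McDuff II₁ factor.

**Definition 2.1.** An embedding $\phi\colon R\to M$ is *split* if $\phi(R)$ is a tensor factor and $\phi(R)^c$ is McDuff. Let $\mathcal P$ be the set of unitary equivalence classes of split embeddings into $M$. Let $E$ be the corresponding set for $M=R$, and put $E_+=E\sqcup\{[\mathrm{id}_R]\}$.

If $\phi\colon R\to M$ and $\chi\colon R\to R$ are split, then so is $\phi\chi$, with relative commutant $\phi(\chi(R)^c)\otimes\phi(R)^c$. Hence $E$ is a semigroup, and the monoid $E_+$ acts on $\mathcal P$ from the right. This action commutes with the left action of $\mathrm{Out}(M)$.

**Lemma 2.2.**

1. *The group $\mathrm{Out}(M)$ acts transitively on $\mathcal P$. For split $\phi$ we have $\phi(R)^c\cong M$, and $\beta\mapsto\mathrm{id}\otimes\beta$ maps $\mathrm{Out}(\phi(R)^c)$ isomorphically onto the stabiliser of $[\phi]$.*
2. *The classifying space of $E_+$ is contractible.*

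*Proof.* (1) Since $\phi(R)^c$ is McDuff, we have $\phi(R)^c\cong R\otimes\phi(R)^c\cong M$. Given a second split embedding $\psi$, tensor $\psi\phi^{-1}$ with any isomorphism $\phi(R)^c\to\psi(R)^c$. This gives an automorphism of $M$ carrying $\phi$ to $\psi$.

An automorphism that fixes $[\phi]$ fixes $\phi(R)$ pointwise after an inner perturbation. It is then of the form $\mathrm{id}\otimes\beta$. A unitary implementing $\mathrm{id}\otimes\beta$ lies in $\phi(R)^c$, which proves injectivity.

(2) Choose an isomorphism $\theta\colon R\otimes R\to R$. Define an endomorphism $T$ of $E_+$ by $T[\chi]=[\theta(\chi\otimes\mathrm{id})\theta^{-1}]$. Let $l,r\in E$ be the classes of $x\mapsto\theta(x\otimes1)$ and $x\mapsto\theta(1\otimes x)$. Then
$$
T[\chi]\cdot l=l\cdot[\chi],\qquad T[\chi]\cdot r=r.
$$
So $l$ and $r$ are natural transformations to $T$, from the identity functor and from the constant functor respectively. The identity of $BE_+$ is therefore null-homotopic. ∎

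**Lemma 2.3.** *If $v\in\mathcal P$ and $a,b\in E_+$ satisfy $va=vb$, then $a=b$.*

*Proof.* See the appendix. ∎

Write $w<v$ if $w=va$ for some $a\in E$. By Lemma 2.3 this is a strict partial order on $\mathcal P$, and the element $a$ is unique.

Finitely many tensor factors of $M$ can be in very general position. The next lemma says that they contain smaller ones which commute, once we allow unitary conjugation.

**Lemma 2.4.** *Let $F\subset\mathcal P$ be finite and non-empty, and choose representatives $\phi_v$ for $v\in F$. There are mutually commuting subfactors $Q_w\cong R$ of $M$ ($w\in F$) and unitaries $u_v\in M$ ($v\in F$) such that*

1. *the $Q_w$ together generate a tensor factor of $M$;*
2. *$u_vQ_wu_v^*\subset\phi_v(R)$ whenever $w\le v$.*

*Proof.* See the appendix. ∎

**Proposition 2.5.** *The poset $\mathcal P$ is contractible.*

*Proof.* It is non-empty because $M$ is McDuff. It suffices to show that the inclusion of each finite non-empty subposet $F$ is null-homotopic.

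Apply Lemma 2.4 and write $Q_w=A_w\otimes B_w$ with $A_w\cong B_w\cong R$. For non-empty $S\subset F$, let $A_S$ be the factor generated by the $A_w$ with $w\in S$, and choose an isomorphism $\psi_S\colon R\to A_S$. The factor $A_S$ is a tensor factor of $M$. Its relative commutant has each $B_w$ as a tensor factor, so $\psi_S$ is split.

If $S\subsetneq S'$, then $\psi_{S'}^{-1}\psi_S$ is split, so $[\psi_S]<[\psi_{S'}]$. Put $S(v)=\{w\in F:w\le v\}$ and $f(v)=[\psi_{S(v)}]$. Then $f\colon F\to\mathcal P$ preserves the order, and $f(v)\le[\psi_F]$ for all $v$.

We claim that $f(v)<v$. The subfactor $u_vA_{S(v)}u_v^*$ is a tensor factor of $M$ and lies in $\phi_v(R)$. Hence it is a tensor factor of $\phi_v(R)$. Its relative commutant in $\phi_v(R)$ contains $u_vB_vu_v^*$, so it is a II₁ subfactor of $\phi_v(R)$ and is isomorphic to $R$. Thus $\phi_v^{-1}\mathrm{Ad}(u_v)\psi_{S(v)}$ is split, which proves the claim.

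Pointwise comparable maps of posets are homotopic. So the inclusion of $F$ is homotopic to $f$, and $f$ is homotopic to a constant map. ∎

## 3. A proof of homological stability

**Theorem 3.1.** *For every McDuff II₁ factor $M$, the homomorphism*
$$
s\colon\mathrm{Out}(M)\to\mathrm{Out}(M\otimes R),\qquad\alpha\mapsto\alpha\otimes\mathrm{id},
$$
*induces an isomorphism on homology.*

*Proof.* Put $G=\mathrm{Out}(M)$. Two isomorphisms $N\to M$ induce isomorphisms $\mathrm{Out}(N)\to G$ that differ by an inner automorphism of $G$. So $H_*(\mathrm{Out}(N))$ is canonically identified with $H_*(G)$ whenever $N\cong M$. In this way $s_*$ becomes an endomorphism of $H_*(G)$. It is idempotent because $R\otimes R\cong R$. It is therefore enough to prove that $s_*$ is surjective.

By Lemma 2.3, the chains $v_0>\dots>v_p$ in $\mathcal P$ correspond bijectively to the elements of $\mathcal P\times E^p$, through
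$$
(v;a_1,\dots,a_p)\longmapsto(v>va_1>\dots>va_1\cdots a_p).
$$
The group $G$ acts on the first coordinate only. Put $L_q=H_q(G;\mathbb Z[\mathcal P])$, which is a right $E_+$-module. Since $\mathcal P$ is contractible, the equivariant homology spectral sequence takes the form
$$
E^1_{p,q}=L_q\otimes\mathbb Z[E^p]\ \Longrightarrow\ H_{p+q}(G).
$$
Its $q$-th row is the normalised bar complex of $E_+$ with coefficients in $L_q$.

The edge map $\varepsilon\colon L_q\to H_q(G)$ is induced by $\mathcal P\to\mathrm{pt}$. Hence $\varepsilon(xa)=\varepsilon(x)$ for all $a\in E_+$. By Shapiro's lemma and Lemma 2.2(1), we have $L_q\cong H_q(G)$, and under this isomorphism $\varepsilon$ is $s_*$.

We now argue by induction on $q$, the case $q=0$ being clear. Suppose that $s_*$ is bijective in all degrees $j<q$. Then $\varepsilon$ is injective on $L_j$, so $E_+$ acts trivially on $L_j$. By Lemma 2.2(2), $E^2_{p,j}=0$ for $p>0$ and $j<q$. Only the column $p=0$ can therefore contribute to $H_q(G)$. This means that $\varepsilon=s_*$ is surjective in degree $q$. ∎

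## 4. Random tensor powers

We now turn to the groups in (1.1). Fix $p\ge0$ and a prime field $k$. For a factor $N\cong R$ put
$$
G(N)=U(N)^p\rtimes\mathrm{Aut}(N).
$$
An automorphism of $N$ induces an inner automorphism of $G(N)$. So $H_*:=H_*(G(N);k)$ is canonically independent of $N$. The tensor product defines homomorphisms
$$
\mu\colon G(N)\times G(N')\to G(N\otimes N').
$$
Restricting $\mu$ to either variable induces the same idempotent endomorphism $s_*$ of $H_*$. Write $\bar H_*=s_*H_*$. Our goal is the following.

**Theorem 4.1.** *We have $\bar H_q=0$ for all $q>0$.*

**Construction 4.2.** A *pattern* $\mathbf a=(J,\pi)$ consists of a non-empty countable set $J$ and a probability measure $\pi$ on the set of finite subsets of $J$.

Choose a factor $C\cong R$ and projections $e_T\in C$, indexed by the finite subsets $T\subset J$, with $\sum_Te_T=1$ and $\tau(e_T)=\pi(T)$. For $u\in U(N)$, let $u^{\otimes T}\in N^{\otimes J}$ have the entry $u$ at the positions in $T$ and $1$ elsewhere. Consider the assignments
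$$
u\longmapsto\sum_Te_T\otimes u^{\otimes T},\qquad
\alpha\longmapsto\mathrm{id}_C\otimes\alpha^{\otimes J}.
$$
The sum converges strongly to a unitary, and $\alpha^{\otimes J}$ exists because $\alpha$ preserves the trace. Both assignments are multiplicative, and the first is equivariant with respect to the second. Applying the first to each of the $p$ unitaries, we obtain a homomorphism
$$
G(N)\to G(C\otimes N^{\otimes J}).
$$
It is natural for isomorphisms in $N$, and it induces an endomorphism $\mathbf a_*$ of $H_*$.

Two partitions of unity in $R$ with the same traces are unitarily conjugate. So $\mathbf a_*$ depends only on the pattern, up to bijections of $J$. Choosing the $e_T$ inside the first factor of $C=R\otimes R$ shows that
$$
\mathbf a_*H_*\subset\bar H_*. \tag{4.1}
$$

We think of a pattern as a random finite subset of $J$. Two patterns $\mathbf a=(J,\pi)$ and $\mathbf b=(J',\pi')$ can be combined in two ways.

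- The pattern $\mathbf a\sqcup\mathbf b$ on $J\sqcup J'$ is the union of independent samples from $\pi$ and $\pi'$.
- The pattern $\mathbf b\circ\mathbf a$ on $J\times J'$ is obtained as follows. Sample $T'$ from $\pi'$, then sample $T_j$ from $\pi$ independently for each $j\in T'$, and take $\bigsqcup_{j\in T'}T_j\times\{j\}$.

**Lemma 4.3.**

1. *We have $(\mathbf b\circ\mathbf a)_*=\mathbf b_*\mathbf a_*$.*
2. *If $q>0$ and $\bar H_i=0$ for $0<i<q$, then $(\mathbf a\sqcup\mathbf b)_*=\mathbf a_*+\mathbf b_*$ on $H_q$.*

*Proof.* (1) Identify
$$
C'\otimes(C\otimes N^{\otimes J})^{\otimes J'}=(C'\otimes C^{\otimes J'})\otimes N^{\otimes(J\times J')}.
$$
The composite homomorphism sends $\alpha$ to $\mathrm{id}\otimes\alpha^{\otimes(J\times J')}$. It sends $u$ to
$$
\sum_{T'}\ \sum_{(T_j)_{j\in T'}}\Big(e'_{T'}\otimes\bigotimes_{j\in T'}e_{T_j}\Big)\otimes u^{\otimes\,\bigsqcup_jT_j\times\{j\}}.
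$$
Collecting the terms with the same exponent gives Construction 4.2 for $\mathbf b\circ\mathbf a$.

(2) The homomorphism for $\mathbf a\sqcup\mathbf b$ is $\mu\circ(\mathbf a\times\mathbf b)\circ\Delta$, where $\Delta$ is the diagonal. For $z\in H_q$ the Künneth formula gives
$$
\Delta_*z=z\times1+1\times z+\sum z'\times z'',
$$
where $z'$ and $z''$ have degrees strictly between $0$ and $q$. By (4.1) and the hypothesis, $\mathbf a_*z'=0$. Hence $(\mathbf a\sqcup\mathbf b)_*z=s_*\mathbf a_*z+s_*\mathbf b_*z$. This equals $\mathbf a_*z+\mathbf b_*z$, again by (4.1). ∎

For $t\in[0,1]$, let $\mathbf h_t$ be the pattern on a single point that selects the point with probability $t$. Let $h_t$ denote its action on $\bar H_q$. Since $(\mathbf h_1)_*=s_*$, Lemma 4.3(1) gives
$$
h_1=1,\qquad h_th_{t'}=h_{tt'}. \tag{4.2}
$$
The next lemma is the swindle.

**Lemma 4.4.** *Let $q>0$ and suppose that $\bar H_i=0$ for $0<i<q$. Then $1-mh_t$ is surjective on $\bar H_q$ for every integer $m\ge1$ and every $t\in[0,1)$.*

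*Proof.* Let $\mathbf m$ be the pattern on $[m]$ that always selects the whole set. It is the union of $m$ copies of $\mathbf h_1$. By Lemma 4.3(2) it acts on $\bar H_q$ as multiplication by $m$.

Let $J$ be the set of finite words in the alphabet $[m]$, and let $T_n$ be the set of words of length at most $n$. Let $\mathbf y$ be the pattern on $J$ that selects $T_n$ with probability $(1-t)t^n$ for $n\ge0$, where $0^0=1$.

The pattern $\mathbf h_t\circ\mathbf y\circ\mathbf m$ lives on $[m]\times J$. It selects the empty set with probability $1-t$, and $[m]\times T_n$ with probability $(1-t)t^{n+1}$. Identify $[m]\times J$ with the set of non-empty words. Adjoining the empty word, which is always selected, we get
$$
\mathbf y\cong\mathbf h_1\sqcup(\mathbf h_t\circ\mathbf y\circ\mathbf m).
$$
By Lemma 4.3, $\mathbf y_*=1+mh_t\mathbf y_*$ on $\bar H_q$. In other words, $(1-mh_t)\mathbf y_*=1$. ∎

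To use this, we show that $h_t$ depends polynomially on $t$. The proof is a cross-effect argument in the sense of Eilenberg and Mac Lane.

**Lemma 4.5.** *Let $r>q$ be an integer, and let $t,\delta\ge0$ satisfy $t+r\delta\le1$. Then on $\bar H_q$,*
$$
\sum_{j=0}^r(-1)^{r-j}\binom rj\,h_{t+j\delta}=0.
$$

*Proof.* Put $V=U(N)^p$ and $W=V^{r+1}\rtimes\mathrm{Aut}(N)$. Write the elements of $W$ as $(v_0,\dots,v_r,\alpha)$. For $1\le i\le r$, let $\rho_i$ be the endomorphism of $W$ that replaces $v_i$ by $1$. These are commuting idempotents, so
$$
\eta=\prod_{i=1}^r(1-\rho_{i*})
$$
is an idempotent on $H_q(W;k)$.

Each $\rho_i$ preserves $V^{r+1}$ and induces the identity on the quotient. So $\eta$ acts on the Hochschild–Serre spectral sequence
$$
H_a(\mathrm{Aut}(N);H_b(V^{r+1};k))\Longrightarrow H_{a+b}(W;k).
$$
By the Künneth formula, $\eta$ acts on $H_b(V^{r+1};k)$ as the projection onto the summands that have positive degree in each of the slots $1,\dots,r$. This projection is zero for $b<r$. Hence $\eta$ vanishes on the graded pieces of a finite filtration of $H_q(W;k)$. Being nilpotent and idempotent, it is zero.

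Choose orthogonal projections $e_0,\dots,e_r\in C$ with $\tau(e_0)=t$ and $\tau(e_i)=\delta$ for $i\ge1$, and let $e$ be their sum. Define a homomorphism $\Phi\colon W\to G(C\otimes N)$ by
$$
\Phi(v_0,\dots,v_r,\alpha)=\Big((1-e)\otimes1+\sum_{i=0}^re_i\otimes v_i,\ \mathrm{id}\otimes\alpha\Big),
$$
where the first entry is read in each of the $p$ components. Let $D\colon G(N)\to W$ be given by $D(v,\alpha)=(v,\dots,v,\alpha)$.

For $S\subset[r]$, the composite $\Phi\circ\prod_{i\in S}\rho_i\circ D$ is Construction 4.2 for $\mathbf h_{t+(r-|S|)\delta}$. Expanding the equation $\Phi_*\eta D_*=0$ gives the result. ∎

*Proof of Theorem 4.1.* We use induction on $q$, so that Lemma 4.4 is available.

Suppose first that $k=\mathbb F_\ell$. Choose a power $r>q$ of $\ell$, and apply Lemma 4.5 with $t=0$ and $\delta=1/r$. The inner binomial coefficients vanish in $k$, so $h_0=h_1=1$. Thus $1-h_0$ is zero. It is also surjective by Lemma 4.4, so $\bar H_q=0$.

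Now let $k=\mathbb Q$. For each $n>q$, the sequence $(h_{j/n})_{0\le j\le n}$ has vanishing differences of order $q+1$. It is therefore given by a polynomial in $j/n$ of degree at most $q$. Passing to common denominators shows that this polynomial does not depend on $n$. So there are endomorphisms $P_0,\dots,P_q$ of $\bar H_q$ with
$$
h_t=\sum_{i=0}^qt^iP_i\qquad(t\in\mathbb Q\cap[0,1]).
$$
Comparing coefficients in (4.2) gives $\sum_iP_i=1$ and $P_iP_j=\delta_{ij}P_i$. Consequently
$$
P_0(1-h_0)=0,\qquad P_i(1-2^ih_{1/2})=0\quad(1\le i\le q).
$$
The operators in brackets are surjective by Lemma 4.4. Hence every $P_i$ is zero, and $\bar H_q=0$. ∎

**Corollary 4.6.** *Let $\mathcal G_\infty$ be the colimit of the crossed modules $\mathcal G_{R^{\otimes n}}$ along the maps $u\mapsto u\otimes1$ and $\alpha\mapsto\alpha\otimes\mathrm{id}$. Then $\mathcal B^2\mathcal G_\infty$ is acyclic.*

*Proof.* By (1.1), the group $N_p\mathcal G_\infty$ is the colimit of the groups $G(R^{\otimes n})$. By Theorem 4.1, the connecting maps vanish on homology in positive degrees, with coefficients in any prime field. So $N_p\mathcal G_\infty$ is acyclic over every prime field, and hence over $\mathbb Z$. Now apply (1.2). ∎

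## 5. The infinite loop space associated with $\mathrm{Out}(R)$

An injection $f\colon[m]\to[n]$ identifies $R^{\otimes m}$ with the tensor factor of $R^{\otimes n}$ at the positions $f(1),\dots,f(m)$. Extending automorphisms by the identity on the remaining positions makes $[n]\mapsto B\mathrm{Out}(R^{\otimes n})$ a functor on $\mathbb I$, where $R^{\otimes0}=\mathbb C$. The maps $(\alpha,\beta)\mapsto\alpha\otimes\beta$ turn it into an $\mathbb I$-FCP. We write
$$
X_R=\operatorname{hocolim}_{\mathbb I}B\mathrm{Out}(R^{\otimes n}).
$$
This space is connected, so it is an infinite loop space by Proposition 1.3.1.

**Theorem 5.1.**

1. *The map $\mathrm{ob}\colon B\mathrm{Out}(R)\to K(\mathbb T,3)$ is a homology isomorphism. Equivalently, $\mathcal B^2\mathcal G_R$ is acyclic.*
2. *The canonical map $B\mathrm{Out}(R)\to X_R$ is a homology isomorphism, and $\mathrm{ob}$ extends, up to homotopy, to a weak equivalence $X_R\to K(\mathbb T,3)$.*

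*Proof.* (1) The crossed module $\mathcal G_\infty$ has kernel $\mathbb T$, with trivial action, and cokernel $O=\operatorname{colim}_n\mathrm{Out}(R^{\otimes n})$. By Proposition 1.2.1 and Corollary 4.6, its class is a map $BO\to K(\mathbb T,3)$ with acyclic homotopy fibre. This map is therefore a homology isomorphism.

By Theorem 3.1, $B\mathrm{Out}(R)\to BO$ is a homology isomorphism as well. The morphism $\mathcal G_R\to\mathcal G_\infty$ is the identity on the kernel $\mathbb T$. So the composite of the two maps is $\mathrm{ob}$.

(2) Every morphism between non-empty objects of $\mathbb I$ is a composite of standard inclusions and a permutation. By Theorem 3.1 it induces a homology isomorphism. Lemma 1.3.2 now gives the first assertion.

It follows that $\mathrm{ob}$ comes from a unique class in $H^3(X_R;\mathbb T)$. By (1), the corresponding map $X_R\to K(\mathbb T,3)$ is a homology isomorphism. Since $X_R$ is an infinite loop space, $\pi_1(X_R)=H_1(X_R)=0$. Whitehead's theorem completes the proof. ∎

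Thus the plus construction of $B\mathrm{Out}(R)$ is $K(\mathbb T,3)$. The cohomology theory produced by the tensor product is ordinary cohomology with coefficients in $\mathbb T$, shifted by three.

**Corollary 5.2.**

1. *We have $H_n(\mathrm{Out}(R))=0$ for $n=1,2,4$, and $H_3(\mathrm{Out}(R))\cong\mathbb T$. In particular, every central extension of $\mathrm{Out}(R)$ splits.*
2. *The rational homology of $\mathrm{Out}(R)$ is the exterior algebra on $\mathbb T\otimes\mathbb Q$, placed in degree three.*
3. *For every prime $\ell$ we have $H^*(\mathrm{Out}(R);\mathbb F_\ell)\cong H^*(K(\mathbb Z,4);\mathbb F_\ell)$.*

*Proof.* Parts (1) and (2) are standard properties of $K(\mathbb T,3)$. For (3), the Bockstein map $K(\mathbb T,3)\to K(\mathbb Z,4)$ has homotopy fibre $K(\mathbb R,3)$, which is acyclic modulo $\ell$. ∎

We can now answer the question from the introduction. A *characteristic class* with coefficients in an abelian group $A$ assigns to each kernel $\bar\alpha\colon\Gamma\to\mathrm{Out}(R)$ a class in $H^n(\Gamma;A)$, naturally in the discrete group $\Gamma$.

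**Corollary 5.3.** *Every characteristic class has the form $\bar\alpha\mapsto\theta(\mathrm{ob}(\bar\alpha))$ for a unique cohomology operation $\theta\in H^n(K(\mathbb T,3);A)$. Two $\Gamma$-kernels on $R$ with the same obstruction induce the same map $H_*(\Gamma)\to H_*(\mathrm{Out}(R))$.*

*Proof.* A characteristic class is determined by its value on the identity kernel. This value lies in $H^n(\mathrm{Out}(R);A)\cong H^n(K(\mathbb T,3);A)$. For the second assertion, the two maps agree after composition with the isomorphism $\mathrm{ob}_*$. ∎

Finally, let $R_{0,1}=R\otimes B(\ell^2)$. Let $\mathrm{mod}\colon\mathrm{Aut}(R_{0,1})\to\mathbb R_{>0}$ record how an automorphism scales the trace, and denote its kernel by $\mathrm{Aut}_{\mathrm{tr}}(R_{0,1})$.

**Corollary 5.4.** *The group $\mathrm{Aut}_{\mathrm{tr}}(R_{0,1})$ is acyclic, and $\mathrm{mod}$ induces an isomorphism on homology.*

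*Proof.* Consider the crossed module $\mathcal G=(U(R_{0,1})\to\mathrm{Aut}_{\mathrm{tr}}(R_{0,1}))$. A trace-preserving automorphism sends $1\otimes e_{11}$ to an equivalent projection. After an inner perturbation it therefore fixes $1\otimes B(\ell^2)$ pointwise. As in Lemma 2.2(1), it follows that the natural morphism $\mathcal G_R\to\mathcal G$ is an isomorphism on kernels and cokernels. By Proposition 1.2.1 and Theorem 5.1, $\mathcal B^2\mathcal G$ is acyclic.

The group $U(R_{0,1})$ is acyclic by [HM83]. So for every $p$, the inclusion
$$
\mathrm{Aut}_{\mathrm{tr}}(R_{0,1})\to U(R_{0,1})^p\rtimes\mathrm{Aut}_{\mathrm{tr}}(R_{0,1})=N_p\mathcal G
$$
is a homology isomorphism. These inclusions form a map from a constant simplicial group. By (1.2), $\mathrm{Aut}_{\mathrm{tr}}(R_{0,1})$ has the homology of $\mathcal B^2\mathcal G$ and is acyclic.

The fundamental group of $R$ is $\mathbb R_{>0}$, so $\mathrm{mod}$ is surjective. The second assertion now follows from the Hochschild–Serre spectral sequence. ∎

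**Remark 5.5.** Our argument does not determine the homology of $\mathrm{Aut}(R)$ or $U(R)$. Theorem 4.1 applies to $\mathrm{Aut}(R)$ after stabilisation, but Lemma 2.4 requires inner perturbations, so we obtain stability only for $\mathrm{Out}(R)$. We also make no claim about factors of type III or about C\*-algebras.

## 6. Appendix (Proofs of lemmas)

**Proof of Lemma 2.3.** Represent $v,a,b$ by embeddings $\phi,\chi,\chi'$. Identify $M$ with $R\otimes N$ so that $\phi(x)=x\otimes1$. By assumption there is a unitary $u\in R\otimes N$ with
$$
u(\chi(x)\otimes1)=(\chi'(x)\otimes1)u\qquad(x\in R).
$$
For some normal functional $\varphi$ on $N$, the element $c=(\mathrm{id}\otimes\varphi)(u)\in R$ is non-zero. It satisfies $c\chi(x)=\chi'(x)c$. The partial isometry $y$ in its polar decomposition satisfies the same relation, and
$$
y^*y\in\chi(R)^c,\qquad yy^*\in\chi'(R)^c.
$$

If $\chi$ or $\chi'$ is the identity, then one of these projections equals $1$. Since $R$ is finite, $y$ is then unitary and $a=b$.

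Otherwise both relative commutants are II₁ factors. Multiplying $y$ on the right by a projection in $\chi(R)^c$, we may assume that $\tau(y^*y)=\tau(yy^*)=1/n$ for some $n$. Choose unital systems of $n\times n$ matrix units $(e_{ij})$ in $\chi(R)^c$ and $(f_{ij})$ in $\chi'(R)^c$, with $e_{11}=y^*y$ and $f_{11}=yy^*$. Then $\sum_if_{i1}ye_{1i}$ is a unitary that conjugates $\chi$ to $\chi'$. ∎

**Proof of Lemma 2.4.** Put $P_v=\phi_v(R)$. Fix a $\|\cdot\|_2$-dense sequence $(x_i)_{i\ge1}$ in the unit ball of $M$. Fix a sequence $(w_k)_{k\ge1}$ in $F$ that takes every value infinitely often. Let $e_{ab}$ be the matrix units of $M_2$.

We construct embeddings $\psi_k\colon M_2\to M$ with mutually commuting ranges, and unitaries $u_{v,k}\in M$ with $u_{v,0}=1$, such that:

- (i) $\|[\psi_k(e_{ab}),x_i]\|_2\le2^{-k}$ for all $i\le k$ and all $a,b$;
- (ii) $\|u_{v,k}-u_{v,k-1}\|_2\le2^{-k}$ for all $v\in F$;
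- (iii) if $j\le k$ and $w_j\le v$, then $\mathrm{Ad}(u_{v,k})\psi_j=\mathrm{Ad}(u_{v,j})\psi_j$, and this embedding has range in $P_v$.

*The inductive step.* Suppose the construction has been carried out up to $k-1$, and put $w=w_k$. Let $B$ be the full matrix algebra generated by the ranges of $\psi_1,\dots,\psi_{k-1}$. For $v\ge w$, let $B_v$ be the full matrix algebra generated by the ranges of the maps $\mathrm{Ad}(u_{v,k-1})\psi_j$ with $j<k$ and $w_j\le v$. If there are no generators, the algebra is $\mathbb C$. We have $B_v\subset P_v$ by (iii).

Since $P_w\cong R$, there is an embedding $\epsilon\colon M_2\to P_w'\cap P_w^\omega$. Its range commutes with $P_w$ and with $P_w^c$, hence with all of $M$. If $v\ge w$, then $cP_wc^*\subset P_v$ for some unitary $c\in M$. Therefore $\epsilon=\mathrm{Ad}(c)\epsilon$ has range in $P_v^\omega$.

By Lemma 1.1.2(1) and (3), we can represent $\epsilon$ by embeddings
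$$
\epsilon_n\colon M_2\to B'\cap M,
$$
and, for each $v\ge w$, also by embeddings
$$
\epsilon_n^v\colon M_2\to B_v'\cap P_v.
$$
The embeddings $\mathrm{Ad}(u_{v,k-1})\epsilon_n$ take values in $B_v'\cap M$, because $u_{v,k-1}^*B_vu_{v,k-1}\subset B$. They also represent $\epsilon$, because the range of $\epsilon$ commutes with $u_{v,k-1}$. Lemma 1.1.2(2), applied in the II₁ factor $B_v'\cap M$, gives unitaries $y_n^v\in B_v'\cap M$ with
$$
\mathrm{Ad}(y_n^vu_{v,k-1})\,\epsilon_n=\epsilon_n^v,\qquad\lim_\omega\|y_n^v-1\|_2=0.
$$
Choose $n$ such that $\epsilon_n$ satisfies (i) and $\|y_n^v-1\|_2\le2^{-k}$ for all $v\ge w$. Put $\psi_k=\epsilon_n$. Put $u_{v,k}=y_n^vu_{v,k-1}$ if $v\ge w$, and $u_{v,k}=u_{v,k-1}$ otherwise. Then (i) and (ii) hold. Condition (iii) holds for $j=k$ by construction. It persists for $j<k$ because $y_n^v$ commutes with $B_v$.

*Passing to the limit.* By (ii), the sequence $(u_{v,k})_k$ converges in $\|\cdot\|_2$ to a unitary $u_v$. Let $Q_w$ be the von Neumann algebra generated by the ranges of the $\psi_k$ with $w_k=w$. These are mutually commuting copies of $R$. By (iii), $u_vQ_wu_v^*\subset P_v$ whenever $w\le v$.

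It remains to show that the factor $Q$ generated by all the $Q_w$ is a tensor factor. The trace-preserving conditional expectation onto $\psi_k(M_2)^c$ is
$$
\mathsf E_k(x)=\tfrac12\sum_{a,b}\psi_k(e_{ab})\,x\,\psi_k(e_{ba}).
$$
By (i), $\|\mathsf E_k(x_i)-x_i\|_2\le2^{1-k}$ for $i\le k$.

The $\mathsf E_k$ extend to commuting orthogonal projections on $L^2(M)$. Their product over $k\ge K$ is the conditional expectation onto
$$
M_K=\bigcap_{k\ge K}\psi_k(M_2)^c.
$$
For $i\le K$, this expectation moves $x_i$ by at most $2^{2-K}$ in $\|\cdot\|_2$.

The algebra $M_K$ contains the full matrix algebra generated by $\psi_1,\dots,\psi_{K-1}$, and the relative commutant of this matrix algebra in $M_K$ is $Q^c$. So $M_K$ is generated by that matrix algebra and $Q^c$, and lies in $Q\vee Q^c$. Letting $K\to\infty$ shows that every $x_i$ belongs to $Q\vee Q^c$. Hence $M=Q\vee Q^c$. ∎
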